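# Γ-Series and Explicit Hypersurfaces without Primitive Algebraic Cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Part I we determine the $p$-adic valuations of the components of a vector-valued Γ-series. This series describes the deformations of a hypersurface with a large cyclic group of symmetries. Part II turns the computation into a criterion of Eisenstein type: a congruence on the equation which excludes primitive algebraic cycles. The criterion gives explicit smooth hypersurfaces over $\mathbb Q$ satisfying the conclusion of the Noether–Lefschetz theorem for algebraic cycles, in every even dimension and every degree $d\ge3$, except for cubic surfaces. In particular, for every $d\ge4$ and every prime $p>20d^6$ the surface
$$z^{d-1}x+p\,(x^{d-1}y+y^{d-1}z+w^{d-1}x+w^d)=0$$
has Picard number one over $\mathbb C$.

**Contents**

Part I: Introduction I

1. The lattice of exponents
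2. The cohomology of $Y_0$
3. The valuations of the Γ-series

Part II: Introduction II

4. A smooth model over a ramified field
5. Subrepresentations of the primitive cohomology

Conclusions

References

# PART I

## Introduction I

On a very general complex hypersurface of even dimension $n$ and degree $d\ge3$, other than a cubic surface, every algebraic class in $H^n$ is a multiple of a power of the hyperplane class. The exceptions form a countable union of subvarieties of the parameter space, so this theorem yields no example over $\mathbb Q$. Terasoma [Te] proved that examples over $\mathbb Q$ exist, but his proof gives no equation. *We solve the problem of writing down such an equation for all $n$ and $d$.*

Fix integers $n\ge2$ and $d\ge3$; we allow $n$ to be odd. Let $r$ be the odd one of the numbers $n+1$, $n+2$, and put
$$m:=d-1,\qquad c:=\Big\lfloor\frac{n+1}{d}\Big\rfloor,\qquad N:=\begin{cases}m^r+1&n\text{ even},\\ (m^r+1)/d&n\text{ odd}.\end{cases}$$
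The coordinates on $\mathbb P^{n+1}$ are $x_0,\dots,x_r$ for even $n$ and $x_1,\dots,x_r$ for odd $n$. Define
$$f_t:=x_r^mx_1+t\sum_{i=1}^{r-1}x_i^mx_{i+1}+t\cdot\begin{cases}x_0^d+x_0^mx_1&n\text{ even},\\ x_1^d&n\text{ odd}.\end{cases}\tag{1}$$
For a prime $p$ we write $v$ for the $p$-adic valuation with $v(p)=1$.

**Condition 1.** The prime $p$ does not divide $m^r+1$. The number $t\in\mathbb Q^*$ has valuation $\kappa:=v(t)$ coprime to $N$, and
$$k\kappa>(n+3)\lfloor\log_p(4kN^2)\rfloor\qquad\text{for all integers }k\ge1.\tag{2}$$

By lemma 3 this condition holds for $t=p$ whenever $p>4(n+3)d^{2n+2}$. The following result is part of theorem 4.

**Theorem 1.** *Let $n$ be even and $(n,d)\neq(2,3)$. Assume condition 1, and let $P$ be any form of degree $d$ with $p$-integral rational coefficients, for instance $P=0$. Then*
$$X:\quad f_t+t^4P=0\tag{3}$$
*is smooth, and $H^n(X_{\mathbb C},\mathbb Q)$ contains no non-zero primitive algebraic class.*

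The proof runs as follows. After adjoining $t^{1/N}$ one can rescale the coordinates so that $X$ becomes a small $p$-adic deformation of a smooth hypersurface $Y_0$. A cyclic group of order $N$ acts on the primitive cohomology of $Y_0$, with each character occurring at most once. We transport a differential form from $X$ to $Y_0$. Its components along the eigenlines are Γ-series, and their values have valuations which are *distinct modulo $\mathbb Z$*. A primitive algebraic class would give a linear relation between these values with unramified coefficients, which is impossible.

**Remark 1.** The explicit examples known to me cover particular degrees and dimensions.

- Shioda [Sh] showed that our surface $Y_0$ has Picard number one when $d\ge5$ is prime. For even $d$ it never does, because the character of order two gives a rational eigenline of type $(1,1)$.
- Van Luijk [vL] answered Mumford's request for an explicit quartic, by counting points modulo two primes.
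- Addington and Auel [AA] found explicit cubic fourfolds, also by counting points.

To my knowledge no equations valid for all degrees were known, even for surfaces.

**Remark 2.** The crystalline obstruction to lifting a cycle class is due to Berthelot and Ogus [BO]. Maulik and Poonen [MP] used it to show that the locus where the Picard number jumps is $p$-adically nowhere dense. Their proof also rests on linear independence of values of power series. Elsenhans and Jahnel [EJ] and Costa and Sertöz [CS] apply lifting obstructions to individual equations by computer. The new point here is that the symmetry of $Y_0$ lets an equation over $\mathbb Q$ carry enough ramification to force the independence.

**Remark 3.** Γ-series were introduced by Gel'fand, Kapranov and Zelevinsky [GKZ]. Stienstra [St] combines the solutions of a hypergeometric system into one vector-valued series and shows that no non-zero linear functional annihilates it. Corollary 1 is a statement of that type at a single $p$-adic point. The reduction formula (6) is of a kind going back to Dwork; see [Kl] for monomial deformations of Fermat hypersurfaces.

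**Example 1.** For quartic surfaces $r=3$ and $N=28$. By lemma 3 the surface
$$z^3x+t\,(x^3y+y^3z+w^3x+w^4)=0$$
has Picard number one if $t$ is a prime larger than $15680$, for instance $t=65537$. The same holds for $t=3^{37}$.

## 1. The lattice of exponents

Let $I$ be the index set of the coordinates and $e_i$ $(i\in I)$ the standard basis of $\mathbb Z^I$. For $u\in\mathbb Z^I$ write $|u|:=\sum u_i$. Call $u$ *positive* if all $u_i\ge1$. Put
$$\mathfrak a_i:=me_i+e_{i+1}\quad(1\le i\le r,\ e_{r+1}:=e_1),$$
and for even $n$ also put $\mathfrak a_0:=de_0$. Define
$$F_0:=\sum_{i\in I}x^{\mathfrak a_i},\qquad Y_0:=\{F_0=0\},\qquad g:=\begin{cases}me_0+e_1&n\text{ even},\\ de_1&n\text{ odd},\end{cases}$$
$$\mathbb M:=\{u\in\mathbb Z^I : d\text{ divides }|u|\},\qquad \mathbb M_0:=\sum_{i\in I}\mathbb Z\mathfrak a_i\subset\mathbb M.$$

Since $r$ is odd,
$$(m^r+1)\,e_1=\sum_{i=1}^r(-1)^{i-1}m^{r-i}\mathfrak a_i,$$
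and the same holds after a cyclic permutation of $1,\dots,r$. So the $\mathfrak a_i$ form a basis of $\mathbb Q^I$. Write $u=\sum\alpha_i(u)\mathfrak a_i$. The formula, together with $e_0=\mathfrak a_0/d$, shows that
$$|\alpha_i(u)|\le |u|/m\qquad\text{if all entries of }u\text{ are non-negative}.\tag{4}$$

**Lemma 1.** *The group $\mathbb M/\mathbb M_0$ is cyclic of order $N$ and is generated by $g$.*

**proof:** The map $\chi(u):=\sum_{i=1}^r(-m)^{i-1}u_i$ identifies $\mathbb Z^r/\langle\mathfrak a_1,\dots,\mathfrak a_r\rangle$ with $\mathbb Z/(m^r+1)$. Moreover $\chi(u)\equiv u_1+\dots+u_r\pmod d$.

For odd $n$, the group $\mathbb M/\mathbb M_0$ therefore corresponds to the subgroup generated by $d=\chi(g)$.

For even $n$ and $u\in\mathbb M$ we have $u_0\equiv-\chi(u)\pmod d$. So $\chi$ is injective on $\mathbb M/\mathbb M_0$, and $\chi(g)=1$. ∎

In particular $N\alpha_i(u)\in\mathbb Z$ for $u\in\mathbb M$.

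**Definition 1.** An element $u\in\mathbb M$, or its class modulo $\mathbb M_0$, is *admissible* if none of the $\alpha_i(u)$ is an integer.

For $1\le i\le r$ one has $u_i=m\alpha_i(u)+\alpha_{i-1}(u)$, with indices taken cyclically in $\{1,\dots,r\}$. So if one of $\alpha_1(u),\dots,\alpha_r(u)$ is an integer, they all are. Hence $u$ is admissible if and only if $\chi(u)\ne0$ in $\mathbb Z/(m^r+1)$ and, for even $n$, also $d\nmid u_0$.

## 2. The cohomology of $Y_0$

**Lemma 2.** *$Y_0$ is smooth over every field in which $m^r+1\neq0$.*

**proof:** Suppose all partial derivatives of $F_0$ vanish at $x$. Since $d$ divides $m^r+1$, we get $x_0=0$ when $n$ is even.

The monomials $M_i=x_i^mx_{i+1}$ satisfy the cyclic system $mM_i+M_{i-1}=0$. Its determinant is $m^r+1$, so all $M_i$ vanish. If $x_{i-1}\neq0$ it follows that $x_i=0$. But then
$$\partial_iF_0=mx_i^{m-1}x_{i+1}+x_{i-1}^m\neq0.$$
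Thus $x=0$. ∎

Let $H$ be the primitive part of $H^n_{dR}(Y_0/\mathbb Q)$. The cup product $\langle\,,\rangle$ is non-degenerate on $H$. Let $\Omega=\sum_i\pm x_i\bigwedge_{j\ne i}dx_j$ be the Euler form, and put $\Omega':=\Omega/\prod x_i$. For positive $u\in\mathbb M$ with $|u|=kd$ define
$$[u]:=\operatorname{Res}\frac{(k-1)!\,x^u\,\Omega'}{F_0^k}\in H.$$

We use the following results of Griffiths [Gr], which hold for any smooth hypersurface $F=0$.

- The residues of forms with a pole of order at most $k$ span the step $\mathrm{Fil}^{n+1-k}$ of the Hodge filtration on the primitive cohomology.
- Taking numerators identifies the graded pieces with the components of degree $kd-n-2$ of the Jacobian ring.
- The forms $kA\,\partial_jF\,\Omega/F^{k+1}$ and $\partial_jA\,\Omega/F^k$ have the same residue class.

It follows that the primitive cohomology equals its $\mathrm{Fil}^c$.

For $b\in\mathbb Z$ write $(\alpha)_b:=\Gamma(\alpha+b)/\Gamma(\alpha)$. Fix a positive $a\in\mathbb M$ with $|a|=(c+1)d$, which is possible because $(c+1)d\ge n+2$. Put
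$$J:=\{\,j : 0\le j<N,\ a+jg\text{ is admissible}\,\}.\tag{5}$$

**Proposition 1.**

1. *The classes $[a+jg]$ with $j\in J$ form a basis of $H$.*
2. *If $u$ is positive and not admissible, then $[u]=0$.*
3. *If $u$ and $u'=u+\sum b_i\mathfrak a_i$, with $b_i\in\mathbb Z$, are positive and admissible, then*
$$[u']=\prod_{i\in I}(\alpha_i(u))_{b_i}\cdot[u].\tag{6}$$

**proof:** Griffiths' relation with $A=x_jx^u/\prod x_i$ reads
$$u_j[u]=\sum_i(\mathfrak a_i)_j\,[u+\mathfrak a_i]\qquad(j\in I).$$
Solving this linear system gives $[u+\mathfrak a_i]=\alpha_i(u)[u]$. One obtains (6) by applying this repeatedly to $u$ and to $u'$, until both reach $u+\sum\max(b_i,0)\mathfrak a_i$. The factor in (6) is non-zero.

The finite group $\operatorname{Hom}(\mathbb Z^I/\mathbb M_0,\mathbb C^*)$ acts diagonally on the coordinates and fixes $F_0$. It acts on $[u]$ by the character $u\bmod\mathbb M_0$. Since the $[u]$ span $H$, it remains to show that every admissible character occurs exactly once in $H\otimes\mathbb C$, and that no other character occurs.

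Let $R$ be the Jacobian ring of $\sum_{i=1}^rx^{\mathfrak a_i}$ in the variables $x_1,\dots,x_r$, with the group action twisted by the character of $x_1\cdots x_r$. Its dimension is $m^r$. The diagonal symmetries of this polynomial form a cyclic group of order $m^r+1$. An element $(\zeta_1,\dots,\zeta_r)\ne1$ of this group has all $\zeta_i\ne1$, because $\zeta_{i+1}=\zeta_i^{-m}$ cyclically. By the Koszul resolution, its trace on $R$ is
$$\prod_{i=1}^r\zeta_i\,\frac{1-\zeta_i^{-1}T^m}{1-\zeta_iT}\;\Big|_{T=1}=(-1)^r=-1.$$
So $R$ is the regular representation minus the trivial one.

For even $n$ one must tensor $R$ with the span of $x_0,\dots,x_0^m$, which contains each non-trivial character of $\mu_d$ once. Passing to the degrees divisible by $d$ selects the characters in $\mathbb M/\mathbb M_0$. By the description following definition 1, exactly the admissible characters remain. ∎

## 3. The valuations of the Γ-series

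Let $\mathcal A$ be the set of exponents of all monomials of degree $d$. For $s=(s_h)_{h\in\mathcal A}$ put
$$F_s:=F_0+\sum_{h\in\mathcal A}s_hx^h,\qquad Y_s:=\{F_s=0\}.$$
When $Y_s$ is smooth, define
$$\omega(s):=\operatorname{Res}\frac{c!\,x^a\,\Omega'}{F_s^{c+1}}\in\mathrm{Fil}^{n-c}H^n_{dR}(Y_s).\tag{7}$$

The Gauss–Manin connection acts by differentiation under the residue sign. So the Taylor series of $\omega$ at $s=0$ with respect to this connection is
$$\Phi(s):=\sum_{l\in\mathbb Z_{\ge0}^{\mathcal A}}\frac{(-s)^l}{l!}\,\Big[a+\sum_hl_hh\Big]=:\sum_{j\in J}\Phi_j(s)\,[a+jg].\tag{8}$$
This means that for the formal horizontal section $\xi(s)$ with initial value $\xi\in H$ one has
$$\langle\xi(s),\omega(s)\rangle=\langle\xi,\Phi(s)\rangle.\tag{9}$$
By (6), each $\Phi_j$ is a Γ-series with rational coefficients. It contains the term $(-s_g)^j/j!$. We show that this term dominates.

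Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, and put $K:=W[1/p]$. Note that $v(K^*)=\mathbb Z$.

**Theorem 2.** *Assume condition 1. Let $s$ have coordinates in a finite extension of $K$, with*
$$v(s_g)=\kappa/N,\qquad v(s_h)\ge2\kappa\quad\text{for }h\ne g.\tag{10}$$
*Then for every $j\in J$ the series $\Phi_j(s)$ converges, and*
$$v(\Phi_j(s))=j\kappa/N-v(j!).$$

**proof:** Consider a term of $\Phi_j$, with multi-index $l$, other than $(-s_g)^j/j!$. Put
$$q:=\sum_hl_h,\qquad k:=\max(1,\lfloor q/N\rfloor),\qquad u:=a+jg,\qquad u':=a+\sum_hl_hh.$$
Then $u'=u+\sum b_i\mathfrak a_i$ for integers $b_i$. Comparing degrees gives
$$\sum_ib_i=q-j.\tag{11}$$
By (6), the quotient of our term by $(-s_g)^j/j!$ is
$$\pm\frac{s^l}{s_g^j}\cdot\frac{q!}{l!}\cdot Q,\qquad Q:=\frac{\prod_{i\in I}(\alpha_i(u))_{b_i}}{(j+1)_{q-j}}.$$
The multinomial coefficient $q!/l!$ is an integer. We estimate the other two factors.

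*The monomial.* If $l$ is supported at $g$, then $q=j+kN$ by lemma 1, and so $v(s^l/s_g^j)=k\kappa$. Otherwise (10) and $j+1\le N$ give
$$v(s^l/s_g^j)\ge\frac{(q-1-j)\kappa}{N}+2\kappa\ge\Big(\frac qN+1\Big)\kappa\ge k\kappa.$$

*The factor $Q$.* It consists of $n+3$ products of consecutive terms of arithmetic progressions with difference $1$. Each product stands in the numerator or in the denominator. Every individual factor is a non-zero element of $\frac1N\mathbb Z$. It lies between $\alpha_i(u)$ and $\alpha_i(u')$ for some $i$, or between $1$ and $\max(q,j)$.

We have $\max(q,j)<(k+1)N$ and $d/m\le3/2$. Also $c\le N/2$, because $N\ge2^n$. By (4), every factor therefore has absolute value at most
$$\tfrac32\big(c+1+\max(q,j)\big)\le\tfrac32\big(k+\tfrac32\big)N\le4kN.$$
Since $p\nmid N$, no factor is divisible by a prime power $p^e>4kN^2$.

Now fix $e\ge1$. In a product of $b$ consecutive factors, the number of factors divisible by $p^e$ differs from $b/p^e$ by less than $1$. By (11), the numerator and the denominator of $Q$ have the same total length. So the terms $b/p^e$ cancel, and each $e$ contributes at least $-(n+3)$ to $v(Q)$. Thus
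$$v(Q)\ge-(n+3)\lfloor\log_p(4kN^2)\rfloor.$$

The quotient therefore has valuation at least
$$k\kappa-(n+3)\lfloor\log_p(4kN^2)\rfloor.$$
This is positive by (2), and it tends to infinity with $q$. ∎

**Corollary 1.** *Under the hypotheses of theorem 2, $\langle\xi,\Phi(s)\rangle\ne0$ for every non-zero $\xi\in H\otimes K$.*

**proof:** The numbers $\xi_j:=\langle\xi,[a+jg]\rangle$ lie in $K$. By proposition 1 they are not all zero. If $\xi_j\ne0$, then
$$v(\xi_j\Phi_j(s))\equiv j\kappa/N\pmod{\mathbb Z}.$$
Since $\kappa$ is coprime to $N$, the non-zero terms of $\sum_j\xi_j\Phi_j(s)$ have distinct valuations. So the sum is not zero. ∎

**Lemma 3.** *Condition 1 holds in each of the following cases.*

1. *$t=p$ and $p>4(n+3)N^2$. This includes all primes $p>4(n+3)d^{2n+2}$.*
2. *$p\nmid m^r+1$, and $t=p^\kappa$ with $\kappa$ coprime to $N$ and $\kappa>(n+3)\log_p(4N^2)$.*

**proof:** In case 1 the prime $p$ exceeds both $N$ and $d$, so $p\nmid m^r+1$. Put $e:=\lfloor\log_p(4kN^2)\rfloor$. If $e=0$ then (2) is clear. If $e\ge1$, then
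$$k\ge p^e/(4N^2)>(n+3)p^{e-1}\ge(n+3)e.$$
The last assertion of case 1 follows from $N\le d^{n+1}$. In case 2 use $4kN^2\le(4N^2)^k$. ∎

# PART II

## Introduction II

We now assume condition 1 and let $X$ be the hypersurface (3). Its dimension $n$ may be even or odd. Our aim is to deduce from corollary 1 a restriction on the Galois subrepresentations of
$$V:=H^n_{\mathrm{prim}}(X_{\overline{\mathbb Q}},\mathbb Q_p).$$

We recall the comparison theorems in the form needed. Let $\mathcal Y$ be smooth and projective over $W[[s_h:h\in\mathcal A]]$. Let $L/K$ be a finite extension, and let $s$ be a point with coordinates in the maximal ideal of $\mathcal O_L$. Write $Y_0/K$ and $Y_s/L$ for the fibres of $\mathcal Y$ at $0$ and at $s$.

**(A)** (Berthelot–Ogus [BO, §2], Ogus [Og, §3].) The formal horizontal sections of the Gauss–Manin connection converge on the open unit polydisc. Evaluation at $s$ gives an isomorphism
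$$\tau_s:H^n_{dR}(Y_0/K)\otimes_KL\longrightarrow H^n_{dR}(Y_s/L).$$
When $H^n_{dR}(Y_0/K)$ is identified with the rational crystalline cohomology of the common special fibre, $\tau_s$ is the Berthelot–Ogus isomorphism.

**(B)** (Faltings [Fa], Tsuji [Ts].) The representation $H^n(Y_{s,\overline K},\mathbb Q_p)$ of $G_L=\operatorname{Gal}(\overline K/L)$ is crystalline. Its module $D_{\rm cris}$ is this crystalline cohomology. The filtration on $D_{dR}=D_{\rm cris}\otimes_KL$ corresponds under $\tau_s$ to the Hodge filtration. These identifications respect primitive parts.

**(C)** (Faltings [Fa], Fontaine [Fo].) The $p$-adic cohomology of a smooth projective variety over $L$ is de Rham, with $D_{dR}=\mathrm{Fil}^0$. Subrepresentations and quotients of crystalline (resp. de Rham) representations are crystalline (resp. de Rham). The functors $D_{\rm cris}$ and $D_{dR}$ are exact on these categories and preserve dimensions.

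The essential feature is that $D_{\rm cris}$ is a vector space over $K$, however ramified $L$ may be.

## 4. A smooth model over a ramified field

Choose $\lambda\in\overline K$ with $\lambda^N=t$, so that $v(\lambda)=\kappa/N$.

**Proposition 2.** *Over $K(\lambda)$, a diagonal change of coordinates identifies $X$ with $Y_s$ for a point $s$ satisfying (10). In particular $X$ is smooth.*

**proof:** Substitute $\lambda^{w_i}x_i$ for $x_i$, where
$$w_0=0,\quad w_i=(-m)^{i-1}\quad(n\text{ even}),\qquad\qquad w_i=\frac{(-m)^{i-1}-1}{d}\quad(n\text{ odd}).$$
The monomials of (1) are multiplied by the following powers of $\lambda$.

| | $x^{\mathfrak a_i}$, $i\ne r$ | $x^{\mathfrak a_r}$ | $x^g$ |
|---|---|---|---|
| $n$ even | $\lambda^0$ | $\lambda^N$ | $\lambda^1$ |
| $n$ odd | $\lambda^{-1}$ | $\lambda^{N-1}$ | $\lambda^0$ |

So $f_t$ becomes $\lambda^N(F_0+\lambda x^g)$ for even $n$, and $\lambda^{N-1}(F_0+\lambda x^g)$ for odd $n$.

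An arbitrary monomial of degree $d$ is multiplied by a power of $\lambda$ with exponent at least $d\cdot\min w_i$. This bound equals $-dm^{r-2}$ for even $n$ and $-(m^{r-2}+1)$ for odd $n$. In both cases it is at least $-N$. After division by $\lambda^N$, resp. $\lambda^{N-1}$, the coefficients coming from $t^4P$ therefore have valuation at least $4\kappa-\kappa-\kappa=2\kappa$. This proves (10).

Finally, $F_s$ has integral coefficients and reduces to $F_0$. So $Y_s$ is smooth by lemma 2. ∎

Lemma 2 also shows that the family $F_s=0$ is smooth over $W[[s_h]]$. Hence (A) and (B) apply to it.

## 5. Subrepresentations of the primitive cohomology

Fix an embedding $\overline{\mathbb Q}\subset\overline K$. Every open subgroup of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ contains the image of $G_L$ for some finite extension $L$ of $K(\lambda)$.

**Theorem 3.** *Let $L$ be a finite extension of $K(\lambda)$, and let $U\subset V$ be a non-zero $G_L$-stable subspace. Then*
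$$\mathrm{Fil}^{c+1}D_{dR}(U)\neq D_{dR}(U).$$

**proof:** By proposition 2 and (B), $V$ is a crystalline representation of $G_L$ with $D_{\rm cris}(V)=H\otimes K$. By (C) there is a non-zero element
$$\xi\in D_{\rm cris}(U)\subset H\otimes K.$$

Suppose the assertion is false. Then $\tau_s(\xi)\in\mathrm{Fil}^{c+1}H^n_{dR}(Y_s/L)$. Since $\omega(s)\in\mathrm{Fil}^{n-c}$, the cup product of these two classes lies in $\mathrm{Fil}^{n+1}H^{2n}_{dR}(Y_s/L)=0$.

On the other hand, $\omega$ is an analytic section over the open unit polydisc, because all fibres there are smooth. By (A) the same holds for the horizontal section through $\xi$. So the power series identity (9) can be evaluated at $s$, and gives
$$\langle\xi,\Phi(s)\rangle=\langle\tau_s(\xi),\omega(s)\rangle=0.$$
This contradicts corollary 1. ∎

**Corollary 2.** *Let $Z$ be a smooth projective complex variety of dimension $n-e$, with $c<e\le n/2$, and let $\varphi:Z\to X_{\mathbb C}$ be a morphism. Then the image of the Gysin map*
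$$\varphi_*:H^{n-2e}(Z,\mathbb Q)\to H^n(X_{\mathbb C},\mathbb Q)$$
*projects to zero in the primitive cohomology.*

**proof:** Spread $(Z,\varphi)$ out to a smooth projective family over a connected variety over $\overline{\mathbb Q}$. The Gysin maps form a morphism of local systems into the constant system $H^n(X_{\mathbb C},\mathbb Q)$, so their image is constant. We may therefore assume that $(Z,\varphi)$ is defined over a number field.

For $L$ large enough, the projection $U\subset V$ of the image is then a quotient of the $G_L$-representation $H^{n-2e}(Z_{\overline{\mathbb Q}},\mathbb Q_p)(-e)$. By (C) it satisfies $D_{dR}(U)=\mathrm{Fil}^eD_{dR}(U)$. As $e\ge c+1$, theorem 3 gives $U=0$. ∎

# Conclusions

We collect the consequences in one statement.

**Theorem 4.** *Let $n\ge2$ and $d\ge3$. Let $p$ and $t$ satisfy condition 1, for instance $t=p$ with $p>4(n+3)d^{2n+2}$ prime. Let $X$ be the hypersurface $f_t+t^4P=0$, where $P$ is any form of degree $d$ with $p$-integral rational coefficients. Write $\eta$ for the hyperplane class.*

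1. *$X$ is smooth.*
2. *Suppose $n$ is even and $(n,d)\ne(2,3)$.*

   *(a) No non-zero element of $V(n/2)$ is fixed by an open subgroup of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Hence the Tate conjecture with $\mathbb Q_p$-coefficients holds for $X$ over every number field.*

   *(b) The algebraic classes in $H^n(X_{\mathbb C},\mathbb Z)$ are the integer multiples of $\eta^{n/2}$. In particular, every subvariety of $X_{\mathbb C}$ of dimension $n/2$ has degree divisible by $d$.*

   *(c) If $n=2$, then $\operatorname{Pic}(X_{\mathbb C})$ is generated by $\mathcal O(1)$.*
3. *Suppose $n$ is odd and $c<(n-1)/2$, for instance $n=3$ and $d\ge5$. Then the Abel–Jacobi map of $X_{\mathbb C}$ vanishes on all algebraically trivial cycles.*
4. *If $d$ divides $n+2$, then $V$ is indecomposable under every open subgroup of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$.*

**proof:** **(1)** is in proposition 2.

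**(2a)** The hypothesis on $(n,d)$ says that $n/2\ge c+1$. A fixed vector would span a subrepresentation $U\simeq\mathbb Q_p(-n/2)$ for some $G_L$. This has $D_{dR}(U)=\mathrm{Fil}^{n/2}D_{dR}(U)$, contrary to theorem 3. The remaining cohomology of $X$ is spanned by powers of $\eta$.

**(2b)** Apply corollary 2 with $e=n/2$ to a resolution of a subvariety. It shows that the class of the subvariety is a rational multiple of $\eta^{n/2}$. By the Lefschetz hyperplane theorem, $H^n(X_{\mathbb C},\mathbb Z)/\mathbb Z\eta^{n/2}$ is torsion free. So the multiple is an integer.

**(2c)** follows from (2b) and $H^1(X,\mathcal O)=0$.

**(3)** The Abel–Jacobi image of the algebraically trivial cycles is generated by images of Jacobians of curves which parametrize families of cycles. The map on cohomology induced by such a family factors through Gysin maps as in corollary 2, with $e=(n-1)/2$. These vanish, because all of $H^n$ is primitive.

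**(4)** In this case $\mathrm{Fil}^c/\mathrm{Fil}^{c+1}$ has dimension one on the primitive cohomology. By theorem 3, every non-zero direct summand of $V$ contributes to it. ∎

Since $P$ is arbitrary, the theorem with $t=p$ covers a full congruence class of integral forms modulo $p^4$. The examples therefore have positive density among integral forms, and they are Zariski dense in the parameter space.

Statement (2) concerns algebraic classes and $p$-adic Tate classes. It excludes primitive Hodge classes wherever the Hodge conjecture is known, namely for surfaces and for fourfolds of degree $3$, $4$ or $5$ [Zu, CM]. For the other pairs $(n,d)$ we make no claim about Hodge classes. Terasoma's existence theorem also covers complete intersections, which we have not treated.
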